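\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{col}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\N}{\mathbb{N}_0}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{\bf Pointwise convergence in $L^1$ along subsequences for reversible Markov operators and for spherical averages on free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Ornstein, the even powers of a reversible Markov operator may diverge almost everywhere on an integrable function. We determine the sets of exponents along which this can never happen. They are exactly the sets with finite splitting number, and the best weak type $(1,1)$ constant is comparable to one plus this number. In particular, every lacunary sequence is good, while some arbitrarily sparse sequences are not. The same characterization holds for the radii of spherical averages in measure preserving actions of free groups.
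\end{abstract}

\section{Introduction}

A reversible Markov operator on a standard probability space $(X,\nu)$ is an operator
\[
Pf(x)=\int_X f(y)\,p(x,dy),
\]
where $p$ is a transition kernel and the measure $\nu(dx)p(x,dy)$ is symmetric. Stein \cite{St} proved that $P^{2n}f$ converges a.e.\ for $f\in L^p$, $p>1$, and the martingale argument of Rota \cite{Ro} extends this to $L\log L$. Ornstein \cite{Or} showed that convergence may fail for $f\in L^1$.

Positive results in $L^1$ are known for particular operators. Bellow and Calder\'on \cite{BC} treated convolution powers of centered, strictly aperiodic measures on $\mathbb Z$ with finite variance, and some heavier tails are covered in \cite{We} and \cite{Cu}. Convolutions on the circle are discussed in \cite{CL}. Recently Spector and Stockdale \cite{SS} bounded the weak type $(1,1)$ constant of the heat maximal operator on $\mathbb R^d$ by $O(\log d)$.

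Here we keep the operator arbitrary and restrict the exponents. The problem is to describe the sets $S\subset\N=\{0,1,\dots\}$ along which the theorem of Stein and Rota remains true in $L^1$. We are not aware of an earlier answer even for $S=\{2^j:j\ge0\}$. Let $C(S)\in[1,\infty]$ be the least constant such that
\[
\lambda\,\nu\Big(\sup_{n\in S}|P^nf|>\lambda\Big)\le C(S)\|f\|_1,\qquad \lambda>0,
\]
for all reversible Markov operators and all $f\in L^1$. We prove that for every nonempty $S$
\begin{equation}\label{main}
c\,(1+s(S))\le C(S)\le C\,(1+s(S)),
\end{equation}
where $s(S)$ is the splitting number of $S$ and $c,C>0$ are absolute constants. If $s(S)<\infty$, then $P^nf$ always converges a.e.\ along the even and along the odd elements of $S$. If $s(S)=\infty$, it may be a.e.\ unbounded along $S$. The splitting number is the Horton--Strahler number of the dyadic tree of $S$. Bateman \cite{Ba} used it to characterize the sets of directions in the plane whose maximal operator is bounded.

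The upper bound starts from the reverse martingale $P^nf(\xi_n)$, where $(\xi_n)$ is the stationary chain. We bound its probability of reaching a high level from below by the second moment method, as in the capacity estimates of \cite{BPP}. The second moment splits into sums over monotone families of functions, and each such sum is controlled by the last member of the family. The lower bound is a quantitative form of two ideas of Ornstein \cite{Or} and Tao \cite{Ta}. Mass can be delayed on sets of very small measure, and the same mass can be used several times once it is released.

The method also applies to spherical averages on free groups, which are not powers of one operator. Along even radii they converge a.e.\ in $L^p$, $p>1$, by Nevo and Stein \cite{NS}, and in $L\log L$ by Bufetov \cite{Bu}, but not in $L^1$ by Tao \cite{Ta}. We show that the good sets of radii in $L^1$ are again those with $s(S)<\infty$. Our counterexamples are not convolutions on abelian groups. Thus we do not decide whether the full sequence of powers of a symmetric measure on $\mathbb Z$ satisfies a weak type $(1,1)$ inequality.

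Section 2 contains the definitions and a description of the splitting number by finite Cantor sets. The necessary condition is proved in Section 3 and the sufficient condition in Section 4. Section 5 deals with free groups.

\section{Splitting number}

A dyadic interval is a set $[i2^j,(i+1)2^j)\cap\N$ with $i,j\in\N$. We put $s(\emptyset)=-1$ and declare that $s(S)\ge0$ for nonempty $S$. For $k\ge0$ we declare that $s(S)\ge k+1$ if there are disjoint dyadic intervals $I,I'$ with
\[
s(S\cap I)\ge k,\qquad s(S\cap I')\ge k.
\]
This defines $s(S)$, possibly infinite. It is monotone in $S$, and $2^{s(S)}\le|S|$ for nonempty $S$. We call $s(S\cap I)$ the \emph{rank} of $I$. By taking the smallest dyadic interval containing $I$ and $I'$, we see that
\begin{equation}\label{halves}
s(S)\ge k+1\iff\text{both halves of some dyadic interval $J$ have rank at least $k$.}
\end{equation}
If $S$ lies in a dyadic interval, then $J$ lies in that interval too.

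The splitting number depends on the dyadic grid, so we also need a notion invariant under translations. A \emph{Cantor set of depth $0$} is a single point. A \emph{Cantor set of depth $k+1$} is a union $T=T_0\cup T_1$ of two Cantor sets of depth $k$, called its left and right parts, whose gap $g=\min T_1-\max T_0$ satisfies
\[
g>0,\qquad g\ge\max(\diam T_0,\diam T_1).
\]
It follows that
\begin{equation}\label{diam}
2\max(\diam T_0,\diam T_1)\le\diam T\le3g.
\end{equation}

\begin{prop}\label{cantor}
If $s(S)\ge2k$, then $S$ contains a Cantor set of depth $k$. If $S$ contains a Cantor set of depth $3k$, then $s(S)\ge k$. Consequently, if $S'\subset\N$ is the image of a subset of $S$ under an increasing affine map, then
\begin{equation}\label{affine}
1+s(S')\le6(1+s(S)).
\end{equation}
\end{prop}

\begin{proof}
The first two claims are clear for $k=0$, and we proceed by induction.

Let $s(S)\ge2k+2$. Applying \eqref{halves} twice, we find disjoint dyadic intervals $K<L$ whose four halves have rank at least $2k$. Choose Cantor sets of depth $k$ in $S$, one in the left half of $K$ and one in the right half of $L$. The two remaining halves lie between them. Hence their union is a Cantor set of depth $k+1$.

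Now let $T=T_0\cup T_1\subset S$ have depth $3k+3$ and gap $g$. Choose $j\ge0$ with $g/2<2^j\le g$. By \eqref{diam}, the left part of $T_0$ has diameter at most $g/2$. It therefore meets at most two consecutive dyadic intervals of length $2^j$, and one of its own parts lies in a single such interval $I$. That part has depth $3k$. In the same way we find an interval $I'$ for $T_1$. Since $2^j\le g$, we have $I\ne I'$, and so $s(S)\ge k+1$.

Increasing affine maps preserve Cantor sets. Thus $s(S')\ge6k$ implies $s(S)\ge k$, which gives \eqref{affine}.
\end{proof}

\section{Necessary condition}

The next theorem gives the lower bound in \eqref{main}, since always $C(S)\ge1$.

\begin{theorem}\label{nec}
If $s(S)\ge2k$, $k\ge1$, then there are an irreducible aperiodic reversible Markov operator $P$ on a finite space and a function $f\ge0$ such that
\begin{equation}\label{finite}
\|f\|_1\le1,\qquad \nu\Big(\sup_{n\in S}P^nf\ge\frac k{192}\Big)\ge\frac14 .
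\end{equation}
If $s(S)=\infty$, then there are a reversible Markov operator $P$ and $0\le f\in L^1$ such that $P^nf\to\int f\,d\nu$ in $L^1$, but
\[
\limsup_{n\in S,\ n\to\infty}P^nf=\infty\qquad a.e.
\]
\end{theorem}

\begin{ex}
Let $S=\{n_1<n_2<\dots\}$ with $n_{j+1}/n_j\to1$. For fixed $k$ and large $a$, the set $S$ meets all $2^k$ dyadic intervals of length $2^{a-k}$ in $[2^a,2^{a+1})$. Hence $s(S)=\infty$.

The set of finite sums of distinct terms of any increasing sequence $(2^{a_j})$, $a_j\in\N$, also has infinite splitting number. Its counting function can grow arbitrarily slowly.
\end{ex}

\begin{proof}[Proof of Theorem \ref{nec}]
By Proposition \ref{cantor}, $S$ contains a Cantor set $T$ of depth $k$. The sets of depth at least $1$ that occur in its recursive construction, including $T$, will be called \emph{blocks}. Each $t\in T$ lies in $k$ nested blocks. Let $\beta(t)$ be the number of those that contain $t$ in their right part. Under the uniform measure on $T$, $\beta$ is binomial with parameters $k$ and $1/2$.

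We first define a chain on $T$. From $t$, it selects each block $B\ni t$ with probability $p_B=1/(4\diam B)$ and jumps to a uniform point of the selected block. With the remaining probability it stays at $t$. By \eqref{diam}, $\sum_{B\ni t}p_B\le1/2$. The transition matrix $R$ of this chain is symmetric.

For $t<t'$ in $T$, let $B$ be the smallest block containing both points and put
\[
\gamma(t,t')=\frac1{8|B|\diam B}.
\]

\begin{lem}\label{tree}
For $t<t'$ in $T$ and $0\le N\le t'-t$ we have $R^N(t',t)\ge N\gamma(t,t')$. Moreover,
\[
\sum_{t\in T,\ t<t'}(t'-t)\gamma(t,t')\ge\frac{\beta(t')}{48}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{tree}]
From any point of $B$ the chain selects $B$ with probability $p_B$, and a larger block with a probability $p'\le p_B$ that does not depend on the point. Conditioned on doing neither, it moves by a symmetric stochastic matrix on $B$. Such a matrix preserves the uniform law.

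Consider the event that in $N$ steps the chain selects $B$ exactly once and never selects a larger block. Given this event, the final position is uniform on $B$. For $1\le N\le\diam B$ the event has probability at least
\[
Np_B(1-2p_B)^{N-1}\ge Np_B/2.
\]
This proves the first claim.

If $t'$ lies in the right part of a block $B$, then the $|B|/2$ points $t$ of its left part satisfy $t'-t\ge\frac13\diam B$. Together they contribute at least $1/48$ to the sum.
\end{proof}

Next we attach a delay line to each point of $T$. Let $H=\max T$ and choose $0<\varepsilon\le1/2$ with $(1+\varepsilon)^H\le2$. Give $X=T\times\{0,\dots,H\}$ the probability measure $\nu(t,i)$ proportional to $\varepsilon^i$. From $(t,i)$ the chain $P$ moves as follows.
\begin{itemize}
\item With probability $\varepsilon/(1+\varepsilon)$ it goes to $(t,\min(i+1,H))$.
\item With probability $1/(1+\varepsilon)$ it goes to $(t,i-1)$ if $i\ge1$, and makes one step of $R$ in $T\times\{0\}$ if $i=0$.
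\end{itemize}
This chain is reversible, irreducible and aperiodic. Put
\[
f=\sum_{t\in T}\varepsilon^{-t}1_{\{(t,t)\}},\qquad\text{so that}\qquad \|f\|_1=\nu(T\times\{0\})\in[1/2,1].
\]
Starting from $(t',0)$, one can reach $(t,t)$ by $t'-t$ steps of $R$ followed by $t$ steps up. By Lemma \ref{tree},
\[
P^{t'}f(t',0)\ge(1+\varepsilon)^{-t'}\sum_{t<t'}R^{t'-t}(t',t)\ge\frac{\beta(t')}{96}.
\]
Since $\beta\ge k/2$ on at least half of $T$, we obtain \eqref{finite}.

Finally, let $s(S)=\infty$. Take $(X_i,\nu_i,P_i,f_i)$ satisfying \eqref{finite} with $k=192\cdot4^i$. On the product space put
\[
P=\bigotimes_{i\ge1}P_i,\qquad f(x)=\sum_{i\ge1}2^{-i}f_i(x_i).
\]
The events $\{\sup_{n\in S}P_i^nf_i(x_i)\ge4^i\}$ are independent and have probability at least $1/4$. By the Borel--Cantelli lemma, $\sup_{n\in S}P^nf=\infty$ a.e. Each $P^nf$ is finite a.e., so the upper limit is infinite as well. Convergence in $L^1$ holds for functions of finitely many coordinates, and therefore for all integrable functions.
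\end{proof}

\section{Sufficient condition}

We turn to the upper bound in \eqref{main}. We shall use Rota's theorem \cite{Ro} in the following form. For every reversible Markov operator and every $g\in L^2$,
\begin{equation}\label{rota}
P^{2n}g\ \text{converges a.e.},\qquad \Big\|\sup_{n\ge0}|P^{2n}g|\Big\|_2\le2\|g\|_2 .
\end{equation}

\begin{theorem}\label{suf}
There is an absolute constant $C$ such that for every reversible Markov operator $P$, every nonempty $S\subset\N$ with $s(S)<\infty$ and every $f\in L^1$,
\begin{equation}\label{weak}
\lambda\,\nu\Big(\sup_{n\in S}|P^nf|>\lambda\Big)\le C(1+s(S))\|f\|_1,\qquad\lambda>0.
\end{equation}
Moreover, $P^nf$ converges a.e.\ along the even elements of $S$ and along the odd elements of $S$.
\end{theorem}

We give some consequences before the proof.

\begin{ex}
The right half of a dyadic interval lies in one of the sets $[2^a,2^{a+1})$. If $S$ has at most $M\ge1$ elements in each of these sets, then \eqref{halves} gives $s(S)\le1+\log_2M$. This covers all lacunary sequences.

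Passing to the right half of a dyadic interval adds a digit $1$ to the common binary prefix of its elements. Hence the integers with at most $r$ nonzero binary digits have splitting number at most $r$.
\end{ex}

\begin{ex}
Let $\mu$ be any symmetric probability measure on a countable group acting on $(X,\nu)$ by measure preserving maps. Then $\sum_g\mu^{*2^j}(g)f(gx)$ converges a.e.\ as $j\to\infty$ for every $f\in L^1$. No assumption on the tails of $\mu$ is needed.
\end{ex}

Theorems \ref{nec} and \ref{suf}, applied to the set $2S$, together with \eqref{affine} give the announced characterization.

\begin{col}
Let $S\subset\N$ be infinite. The sequence $(P^{2n}f)_{n\in S}$ converges a.e.\ for every reversible Markov operator $P$ and every $f\in L^1$ if and only if $s(S)<\infty$.
\end{col}

\begin{proof}[Proof of Theorem \ref{suf}]
For $f\in L^2$ the convergence follows from \eqref{rota}, applied to $f$ and to $Pf$. It extends to $L^1$ by density once \eqref{weak} is known.

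In proving \eqref{weak} we may assume that $S$ is finite, $f\ge0$ and $\lambda=1$. Split $E=\{\max_{n\in S}P^nf>1\}$ into disjoint sets $E_n\subset\{P^nf>1\}$, $n\in S$. Let $(\xi_n)_{n\ge0}$ be the stationary chain with operator $P$, and put
\[
A=\sum_{n\in S}1_{E_n}(\xi_n).
\]
By reversibility,
\[
P^nf(\xi_n)=\E\big(f(\xi_0)\mid\xi_n,\xi_{n+1},\dots\big).
\]
This is a reverse martingale, and it exceeds $1$ at some time if $A>0$. Doob's inequality gives $\PP(A>0)\le\|f\|_1$. By the Cauchy--Schwarz inequality,
\[
\nu(E)^2=(\E A)^2\le\|f\|_1\,\E A^2
=\|f\|_1\sum_{n,m\in S}\langle P^{|n-m|}1_{E_n},1_{E_m}\rangle .
\]
The following lemma bounds the last sum by $C(1+s(S))\nu(E)$, which proves \eqref{weak}.
\end{proof}

\begin{lem}\label{energy}
Let $S$ be finite, and let $g_n\in L^2$, $n\in S$, be real functions with disjoint supports. Then, with an absolute constant $C$,
\[
\sum_{n,m\in S}\langle P^{|n-m|}g_n,g_m\rangle\le C(1+s(S))\sum_{n\in S}\|g_n\|_2^2 .
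\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{energy}]
Since $P$ preserves positivity, we may assume that $g_n\ge0$. The left side equals $\E(\sum_ng_n(\xi_n))^2$. We may therefore treat even and odd $n$ separately, at the cost of a factor $2$. By \eqref{affine}, it is then enough to prove the estimate with $P^2$ in place of $P$. We prove it for $Q=\eta P^2$, uniformly in $0<\eta<1$, and let $\eta\to1$.

The spectrum of $Q$ lies in $[0,\eta]$. Put
\[
\tau_0(\lambda)=1,\qquad \tau_j(\lambda)=\lambda^{2^{j-1}}\ \ (j\ge1),\qquad \psi_j=\tau_j-\tau_{j+1}.
\]
We first compare the Poisson kernel with the Fej\'er kernels
\[
F_L(\theta)=\sum_{d\in\mathbb Z}(1-|d|/L)_+e^{id\theta}\ge0 .
\]
Let $0\le\lambda<1$ and $|\theta|\le\pi$. Write $\varepsilon=1-\lambda$ and $\delta=\max(\varepsilon,|\theta|/\pi)$, so that $|1-\lambda e^{i\theta}|\ge\delta$. Choose $j\ge0$ with $2^j\le1/\delta<2^{j+1}$. Then
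\[
F_{2^j}(\theta)\ge\frac4{\pi^2}\,2^j,\qquad \psi_j(\lambda)\ge\frac{2^j\varepsilon}8 .
\]
The first bound holds because $2^j|\theta|\le\pi$. The second is clear for $j=0$. For $j\ge1$ put $M=2^{j-1}$. Then $M\varepsilon\le1/2$, so $\lambda^M\ge1/2$ and $1-\lambda^M\ge M\varepsilon/2$. We conclude that
\[
\sum_{d\in\mathbb Z}\lambda^{|d|}e^{id\theta}
=\frac{1-\lambda^2}{|1-\lambda e^{i\theta}|^2}
\le\frac{2\varepsilon}{\delta^2}
\le16\pi^2\sum_{j\ge0}\psi_j(\lambda)F_{2^j}(\theta).
\]
An inequality between symbols implies the same inequality between their Toeplitz forms. By the spectral theorem,
\begin{equation}\label{toeplitz}
\sum_{n,m}\langle Q^{|n-m|}g_n,g_m\rangle
\le16\pi^2\sum_{j\ge0}\sum_{n,m}\Big(1-\frac{|n-m|}{2^j}\Big)_+\langle\psi_j(Q)g_n,g_m\rangle .
\end{equation}

Fix $J$ and let $a$ be uniform on $\{0,\dots,2^J-1\}$. For $j\le J$, the points $n+a$ and $m+a$ lie in the same dyadic interval of length $2^j$ with probability $(1-|n-m|2^{-j})_+$. Hence the terms with $j\le J$ in the sum on the right of \eqref{toeplitz} add up to the mean of
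\begin{equation}\label{grid}
\sum_{j=0}^J\ \sum_{|I|=2^j}\langle\psi_j(Q)g_I,g_I\rangle,
\qquad g_I=\sum_{n\in S:\ n+a\in I}g_n .
\end{equation}
It remains to bound \eqref{grid} uniformly in $a$ and $J$.

Compute ranks with respect to $S+a$, and consider the dyadic intervals of length at most $2^J$ and of a given rank $k\ge0$. The maximal ones are disjoint. Rank is monotone under inclusion, and by \eqref{halves} at most one half of an interval has the same rank as the interval itself. So the intervals of rank $k$ inside a maximal one form a single chain
\[
I_b\subset I_{b+1}\subset\dots\subset I_l,\qquad |I_j|=2^j.
\]
Write $h_j=g_{I_j}$, $h_{b-1}=0$ and $Q_j=\tau_j(Q)$. The functions $h_j$ are nonnegative and increase with $j$. Summation by parts and \eqref{rota} give
\begin{align*}
\sum_{j=b}^l\langle(Q_j-Q_{j+1})h_j,h_j\rangle
&\le\sum_{j=b}^l\langle h_j-h_{j-1},\,Q_j(h_j+h_{j-1})\rangle\\
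&\le2\Big\langle h_l,\ \sup_{n\ge0}P^{2n}h_l\Big\rangle\le4\|h_l\|_2^2 .
\end{align*}
Since the $g_n$ have disjoint supports, all chains of rank $k$ together contribute at most $4\sum_n\|g_n\|_2^2$ to \eqref{grid}. By \eqref{affine}, the number of ranks is at most $1+s(S+a)\le6(1+s(S))$. This proves the lemma.
\end{proof}

\section{Spherical averages on free groups}

Let $\mathbb F$ be a free group on $r\ge2$ generators, and put $q=2r-1$. The generators and their inverses are called letters. For a measure preserving action of $\mathbb F$ on $(X,\nu)$, let $\sigma_nf(x)$ be the average of $f(wx)$ over the reduced words $w$ of length $n$. By \cite{NS}, for $f\in L^2$ both $\sigma_{2n}f$ and $(\sigma_n+\sigma_{n+1})f$ converge a.e. Hence $\sigma_{2n+1}f$ does too.

Let $C_{\mathbb F}(S)$ be the best weak type $(1,1)$ constant of $\sup_{n\in S}|\sigma_nf|$ over all such actions.

\begin{theorem}\label{free}
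There are $c_r,C_r>0$ such that for every nonempty $S\subset\N$,
\[
c_r(1+s(S))\le C_{\mathbb F}(S)\le C_r(1+s(S)).
\]
If $s(S)<\infty$, then for every action and every $f\in L^1$ the averages $\sigma_nf$ converge a.e.\ along the even elements of $S$ and along the odd elements of $S$. If $s(S)=\infty$, then there are an action and $0\le f\in L^1$ with $\limsup_{n\in S,\,n\to\infty}\sigma_nf=\infty$ a.e.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{free}]
We begin by transferring Lemma \ref{energy} to spheres. We have $\sigma_d=p_d(\sigma_1)$, where $p_0=1$, $p_1=\lambda$ and
\[
(q+1)\lambda p_d=qp_{d+1}+p_{d-1},\qquad d\ge1.
\]
Thus
\[
\sum_{d\ge0}p_d(\lambda)z^d=\frac{q-\lambda z}{q-(q+1)\lambda z+z^2}.
\]
For $-1<\lambda<1$ the denominator has no zeros in $|z|\le1$. Taking twice the real part at $z=e^{i\theta}$ and subtracting $1$, we get
\[
\sum_{d\in\mathbb Z}p_{|d|}(\lambda)e^{id\theta}
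=\frac{(q^2-1)(1-\lambda^2)}{(q+1)^2(\cos\theta-\lambda)^2+(q-1)^2\sin^2\theta}
\le2\,\frac{1-\lambda^2}{|1-\lambda e^{i\theta}|^2}.
\]
The resulting inequality between finite Toeplitz matrices extends to $\lambda=\pm1$ by continuity. Now $\sigma_1$ is a reversible Markov operator. So the spectral theorem and Lemma \ref{energy} give, for finite $S$ and functions $g_n$ with disjoint supports,
\begin{equation}\label{freeenergy}
\sum_{n,m\in S}\langle\sigma_{|n-m|}g_n,g_m\rangle\le C(1+s(S))\sum_{n\in S}\|g_n\|_2^2 .
\end{equation}

\smallskip
\emph{The upper bound.} Let $S$ be finite and $f\ge0$. Split $E=\{\max_{n\in S}\sigma_nf>1\}$ into disjoint sets $E_n\subset\{\sigma_nf>1\}$. Let $b_1,b_2,\dots$ be a random reduced sequence of letters. That is, $b_1$ is uniform and, given the past, $b_{n+1}$ is uniform among the letters other than $b_n^{-1}$. Take an independent $\xi_0$ with law $\nu$ and put $\xi_n=b_n\xi_{n-1}$. Each $\xi_n$ has law $\nu$ and is independent of all the letters. Therefore the reverse martingale
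\[
\E\big(f(\xi_0)\mid\xi_n,b_{n+1},b_{n+2},\dots\big)
\]
has the form $v_n(\xi_n,b_{n+1})$, where the average of $v_n(x,b)$ over the letters $b$ is $\sigma_nf(x)$.

For $x\in E_n$, let $b(x)$ be the first letter, in a fixed order, with $v_n(x,b(x))>1$. Put
\[
A=\sum_{n\in S}1_{\{\xi_n\in E_n,\ b_{n+1}=b(\xi_n)\}}.
\]
Then $\E A=\nu(E)/(2r)$. Doob's inequality gives $\PP(A>0)\le\|f\|_1$, and \eqref{freeenergy} gives $\E A^2\le C(1+s(S))\nu(E)$. By the Cauchy--Schwarz inequality,
\[
\nu(E)\le4r^2C(1+s(S))\|f\|_1 .
\]
This proves the upper bound, and convergence follows by density.

\smallskip
\emph{The lower bound.} Let $T\subset S$ be a Cantor set of depth $k\ge1$, and let $R,\gamma,\beta$ be as in Section 3. We shall construct an action and $f\ge0$ with
\begin{equation}\label{freelower}
\|f\|_1\le1,\qquad\nu\Big(\max_{t\in T}\sigma_tf\ge ck\Big)\ge c,
\end{equation}
where $c>0$ is absolute.

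Fix $H>\max T$ and let $W=\{w\in\mathbb F:|w|\le H\}$. The \emph{height} of $w$ is $H-|w|$. For each generator $a$, extend the partial bijection $w\mapsto aw$ of $W$ to a permutation. This defines an action $w\mapsto g\cdot w$ of $\mathbb F$ on $W$. Call the step from $w$ by a letter $b$ \emph{flat} if the group product $bw$ lies outside $W$. A flat step joins points of height $0$, and its reverse is flat. Every other step changes the height by one. From each point of height less than $H$ exactly one letter leads up.

Let a random reduced sequence of letters act on $W$. Given the past, a step goes up with probability at most $1/q$. The probability is exactly $1/q$ after a flat step or a step up, as long as the height is less than $H$. A step down cannot be followed by a step up.

Suppose the path is at height $0$ at some time. If it is at positive height at a given later time, and its last visit to height $0$ was $i\ge1$ steps before, then that visit was followed by at least $\lfloor i/2\rfloor+1$ consecutive steps up. So the conditional probability of positive height is at most
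\[
\sum_{i\ge1}q^{-\lfloor i/2\rfloor-1}=\frac1q+\frac2{q(q-1)}\le\frac23 .
\]
From height $0$ the next step is flat with probability at least $2/3$. Hence, given the path up to a visit to height $0$, any specified later step is flat with probability at least $2/9$. Let $N_d$ be the number of flat steps among the first $d$. For a path starting at height $0$, two applications of this bound give
\begin{equation}\label{flat}
\E\big(N_d\,1_{\{\text{step $d$ is flat}\}}\big)\ge(2/9)^2d,\qquad d\ge1.
\end{equation}

We now let the chain $R$ run during the flat steps. Since $R$ is doubly stochastic, the Birkhoff--von Neumann theorem gives a law $\kappa$ on the permutations of $T$ with $\kappa(\pi t=t')=R(t,t')$. By symmetry of $R$, the same identity holds for $\pi^{-1}$. Let $\Omega$ be the probability space of independent permutations $\omega(h,a)$ with law $\kappa$, indexed by $h\in\mathbb F$ and the generators $a$. The group acts on it by $(g\omega)(h,a)=\omega(hg,a)$.

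Give $X=W\times\Omega\times T$ the product measure $\nu$, with $W$ and $T$ uniform. Let a generator $a$ act by
\[
a(w,\omega,t)=(a\cdot w,\ a\omega,\ \pi t),
\]
where $\pi=\omega(e,a)$ if the step from $w$ by $a$ is flat, and $\pi$ is the identity otherwise. These maps are measure preserving bijections, so they define an action of $\mathbb F$. The coordinate $\omega(h,a)$ belongs to the edge $\{h,ah\}$ of the Cayley tree, and a reduced word crosses each edge at most once. Thus, for a fixed reduced word, a fixed $w$ and random $\omega$, the last coordinate makes one independent step of $R$ at each flat step.

Let $E_t$ be the set of points with height $0$ and last coordinate $t$, and let $E=\bigcup_{t\in T}E_t$. Let $f$ equal $q^t$ at the points with height $t$ and last coordinate $t$, for $t\in T$, and $0$ elsewhere. Then
\[
\|f\|_1=\nu(E)\in[1/2,1].
\]
For $x\in E_{t'}$ define
\[
U(x)=\sum_{t\in T,\ t<t'}\PP_x\big(\text{step $t'-t$ is flat and ends in }E_t\big),
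\]
where $\PP_x$ refers to the random reduced path started at $x$. After such a step the path makes $t$ steps up with probability $q^{-t}$, and then $f$ equals $q^t$. Hence $\sigma_{t'}f\ge U$ on $E_{t'}$.

Averaging over $\omega$ and using Lemma \ref{tree} and \eqref{flat}, we see that the mean of $U$ on $E_{t'}$ is at least
\[
(2/9)^2\sum_{t<t'}(t'-t)\gamma(t,t')\ge(2/9)^2\,\frac{\beta(t')}{48}.
\]
So $\int_EU\,d\nu\ge c_1k\,\nu(E)$ with an absolute $c_1>0$. On the other hand, $U\le K1_E$ on $E$, where
\[
Kg=\sum_{t,t'\in T}1_{E_{t'}}\,\sigma_{|t-t'|}(1_{E_t}g).
\]
The operator $K$ is self-adjoint and preserves positivity. Since $s(T)\le\log_2|T|=k$, inequality \eqref{freeenergy} bounds its norm on $L^2$ by $2Ck$. Therefore $\int_EU^2\,d\nu\le4C^2k^2\nu(E)$, and the Paley--Zygmund inequality yields \eqref{freelower}.

Together with Proposition \ref{cantor} and the trivial bound $C_{\mathbb F}(S)\ge1$, this proves the lower bound. If $s(S)=\infty$, take actions and functions $f_i$ satisfying \eqref{freelower} with $k=4^i$. Consider the diagonal action on the product of these spaces and $f(x)=\sum_{i\ge1}2^{-i}f_i(x_i)$. The Borel--Cantelli argument from the proof of Theorem \ref{nec} gives $\limsup_{n\in S,\,n\to\infty}\sigma_nf=\infty$ a.e.
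\end{proof}

\end{document}
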